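\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ma}{{\rm Ma}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

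\title{Nonuniqueness and instability of Boltzmann\\ shock profiles for gas mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the internal structure of a kinetic shock need not be determined by its end states, and need not be stable. For every Mach number greater than one there is a mixture of six species of hard spheres, with positive nonadditive cross sections, whose Boltzmann equation has three distinct nonnegative profiles for the same Lax shock. At least one of them is spectrally and nonlinearly unstable. With more species the number of profiles is arbitrarily large. The proof combines a Chapman--Enskog reduction to the multi-fluid Euler equations, valid at any amplitude, with a Melnikov analysis of bound states of two shocks.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns standing shock profiles
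\begin{equation}\label{prof}
f=(f_i(x,v))_{i},\qquad \lim_{x\to\pm\infty}f(x,\cdot)=M_\pm ,
\end{equation}
of the Boltzmann equation for a mixture of hard-sphere gases,
\begin{equation}\label{boltz}
\D_tf_i+v_1\D_xf_i=\sum_jk_{ij}\,Q_{ij}(f_i,f_j),\qquad x\in\RR,\quad v\in\RR^3 .
\end{equation}
Here $M_\pm$ are equilibria related by the Rankine--Hugoniot conditions. Equation \eqref{boltz} is an infinite-dimensional semilinear relaxation system with a convex entropy. Its profile equation is degenerate, since $v_1$ takes all real values.

The shock structure problem asks whether a profile exists, whether it is unique up to translation, and whether it is stable. For weak shocks the answers are positive. For a single gas, Caflisch and Nicolaenko \cite{CN} constructed the profile, Liu and Yu \cite{LY} proved its positivity and its stability under zero-mass perturbations, and Yu \cite{Yu} treated general perturbations. M\'etivier and Zumbrun \cite{MZ1,MZ2} obtained existence and uniqueness near the Chapman--Enskog approximation, by a method that covers both general semilinear relaxation systems and the Boltzmann equation. For relaxation systems, spectral stability then follows from \cite{MaZ}. Weak profiles have since been constructed for the Landau equation \cite{ABN} and for binary mixtures \cite{DLZ}.

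Uniqueness in a larger class of solutions, and nonlinear stability, are the questions left in \cite{MZ1}. They are posed there for weak shocks. Behind them lies the question of whether uniqueness and stability come from the smallness of the amplitude, or from the structure of the equations and the $H$-theorem. The Navier--Stokes equations for an ideal gas suggest the second answer: their profiles are unique at every amplitude \cite{Gi}, and numerical studies find them stable \cite{HLZ}.

Our main result is that, for the Boltzmann equation of a mixture, {\it both uniqueness and stability can fail, at any prescribed Mach number}. The underlying Euler shock is that of an ideal monatomic gas, so the phenomenon is due to the internal structure alone. We know of no earlier example of a nonunique or unstable Boltzmann shock profile. Section \ref{model} describes the model, and Section \ref{results} states the theorem and its limitations.

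The mechanism is the following. Take two gases, each able to carry the given shock by itself, and let them collide with each other only rarely. A profile of the mixture is then a bound state of two shocks, whose separation $s$ solves a balance equation $\cM(s)=0$. Ordinarily, the exchange of momentum and heat pulls the two shocks together. However, strong heating has the opposite effect, and so does friction at high compression ratios. Thus $\cM$ need not be monotone. Its simple zeros give distinct profiles, and of two zeros with opposite slopes, one gives an unstable profile.

To carry this out we make collisions between like particles dominant. This reduces \eqref{boltz} to a finite-dimensional system, in which the shock of a gas of heavy and light particles can be computed explicitly. The reduction follows the scheme of \cite{MZ1}, namely a macro--micro decomposition of the stationary equation and a contraction mapping. The small parameter, though, is a ratio of cross sections and not the amplitude. Since the temperature varies by a large factor, no single Maxwellian weight is adapted to the problem, and we replace energy estimates by Wiener's theorem in weighted $L^1$ spaces.

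Related phenomena are known for fluid models. Transonic nozzle flows can have several steady shock positions, some of them unstable \cite{L,EGM}; our mechanism is modeled on this, with one shock playing the part of the nozzle. The two-fluid model of cosmic-ray shocks has multiple solutions with different downstream states \cite{DV}. Unstable viscous shocks for artificial systems with a convex entropy were found numerically in \cite{BFZ}. The formal reduction to a multi-fluid system goes back at least to \cite{GS}.

\section{Model, assumptions, and the reduced system}\label{model}

\subsection{The mixture}

A {\it hard-sphere mixture} is a finite family of masses $m_i>0$ and cross sections $\sigma_{ij}=\sigma_{ji}>0$. Its collision operators are defined by
\begin{equation}\label{Qdef}
\int Q_{ij}(f,g)\varphi\,dv=\frac1{4\pi}\int|v-v_*|f(v)g(v_*)\big(\varphi(v')-\varphi(v)\big)\,d\omega\,dv_*\,dv,
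\end{equation}
where $\omega\in S^2$ and
\[
V=\frac{m_iv+m_jv_*}{m_i+m_j},\qquad v'=V+\frac{m_j}{m_i+m_j}|v-v_*|\,\omega .
\]
We write $Q_{ij}^+$ for the gain term, and $Q=Q_{ii}$, which does not depend on $i$. All functions of $v$ are taken invariant under orthogonal transformations of $(v_2,v_3)$.

The distribution of species $i$ is written $q_if_i$, where the constant $q_i>0$ is its particle flux through the shock. This gives \eqref{boltz} with $k_{ij}=\sigma_{ij}q_j$. Conversely, positive numbers $k_{ij}$ come from a mixture as soon as
\begin{equation}\label{sym}
q_ik_{ij}=q_jk_{ji}.
\end{equation}

Let $\psi_i=(1,m_iv_1,\frac12m_i|v|^2)$, and let $\la\cdot,\cdot\ra$ denote integration in $v$. The Maxwellian $M_i[n,u,T]$ with density $n$, velocity $(u,0,0)$ and temperature $T$ has moments $U_i=\la\psi_i,M_i\ra$ and fluxes
\begin{equation}\label{flux}
F_i=\la v_1\psi_i,M_i\ra=nu\,(1,P_i,E_i),\quad P_i=m_iu+\frac Tu,\quad E_i=\frac{m_iu^2}2+\frac{5T}2 .
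\end{equation}
We call the state {\it nonsonic} if $u>0$ and $m_iu^2\ne\frac53T$. On each of the two nonsonic regions the fluxes are smooth coordinates, and we write $M(F)$ for the family of Maxwellians with fluxes $F=(F_i)$.

\begin{ass}\label{ends}
The mean mass is one: $\sum q_im_i=\sum q_i$. The end states are $M_\pm=(M_i[1/u_\pm,u_\pm,T_\pm])_i$, where $u_->u_+>0$ and
\begin{equation}\label{RH}
u_\pm+T_\pm/u_\pm=\bar P,\qquad \tfrac12u_\pm^2+\tfrac52T_\pm=\bar E
\end{equation}
for some constants $\bar P,\bar E$.
\end{ass}

These are the Lax shocks of an ideal monatomic gas. There is one for each value $\Ma>1$ of the Mach number $\Ma=(3u_-^2/5T_-)^{1/2}$, and
\begin{equation}\label{lax}
\frac{u_-}{u_+}=\frac{4\Ma^2}{\Ma^2+3}<4,\qquad T_+>T_-,\qquad u_+^2<\tfrac53T_+ .
\end{equation}

\subsection{Function spaces}

Given $\beta>0$, set $W_i=\exp(\beta m_i|v|^2)$, $\la v\ra=(1+|v|^2)^{1/2}$, and
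\[
Y_p=L^1(\la v\ra^pW_i\,dv),\qquad X_p=W^{1,1}(\RR;Y_p),\qquad p=0,1 .
\]
We use the same symbols for the products over all species. Conservation of energy gives $W_i(v')\le W_i(v)W_j(v_*)$, so that
\begin{equation}\label{bil}
\|Q_{ij}(f,g)\|_{Y_0}+\|Q^+_{ij}(f,g)\|_{Y_0}\le C\big(\|f\|_{Y_1}\|g\|_{Y_0}+\|f\|_{Y_0}\|g\|_{Y_1}\big).
\end{equation}
Since $W^{1,1}\subset L^\infty$, the same bound holds with $X_p$ in place of $Y_p$. One of the two factors may also be a bounded function of $x$ with integrable derivative, measured in the norm $\|f\|_{L^\infty}+\|f'\|_{L^1}$.

\subsection{The multi-fluid system}

We take $k_{ii}=1/\delta$ with $\delta$ small, and set
\[
\cC_i(f)=\sum_{j\ne i}k_{ij}Q_{ij}(f_i,f_j),\qquad \cS_i(f)=\la\psi_i,\cC_i(f)\ra .
\]
As $\delta\to0$, each species formally becomes Maxwellian, and \eqref{boltz} reduces to
\begin{equation}\label{mf}
\D_tU+\D_xF=\cS(M(F)).
\end{equation}

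\begin{lem}\label{exch}
Let $\mu_{ij}=m_im_j/(m_i+m_j)$ and $s_{ij}^2=T_i/m_i+T_j/m_j$. Then $\cS_i(M)=\sum_{j\neq i}k_{ij}(0,r_{ij},e_{ij})$, where
\begin{equation}\label{re}
\begin{aligned}
r_{ij}&=n_in_j\mu_{ij}s_{ij}\,\phi\,(u_j-u_i),\\
e_{ij}&=\frac{m_iu_i+m_ju_j}{m_i+m_j}\,r_{ij}+\frac{4n_in_j\mu_{ij}s_{ij}\,\chi}{m_i+m_j}\,(T_j-T_i).
\end{aligned}
\end{equation}
Here $\phi$ and $\chi$ are universal smooth, even, positive functions of $(u_i-u_j)/s_{ij}$, and $\phi(0)=\frac43\chi(0)$.
\end{lem}

\begin{proof}
Let $\zeta=v-v_*$. On average over $\omega$, the particle of species $i$ gains the momentum $-\mu_{ij}\zeta$ and the energy $-\mu_{ij}V\cdot\zeta$. Under the normalized product of the two Maxwellians, $\zeta$ is Gaussian with mean $(u_i-u_j,0,0)$ and covariance $s_{ij}^2{\rm Id}$. Define $\phi,\chi$ by
\[
{\mathbb E}\,|\zeta|\zeta_1=s_{ij}(u_i-u_j)\phi,\qquad {\mathbb E}\,|\zeta|=s_{ij}\chi .
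\]
The covariance of $V$ and $\zeta$ is $(T_i-T_j)(m_i+m_j)^{-1}{\rm Id}$. Gaussian integration by parts and the identity ${\rm div}(|\zeta|\zeta)=4|\zeta|$ give both \eqref{re} and the value of $\phi(0)$.
\end{proof}

By \eqref{sym}, $\cS(f)$ lies for every $f$ in the space
\[
\cV=\Big\{z=(z_i^0,z_i^1,z_i^2)_i:\ z_i^0=0\ \text{for all }i,\quad \sum q_iz_i^1=\sum q_iz_i^2=0\Big\}.
\]
The profile equation of \eqref{mf} is therefore the ODE
\begin{equation}\label{mfprof}
F'=\cS(M(F)),\qquad F\in F_-+\cV=F_++\cV ,
\end{equation}
where $F_\pm$ are the fluxes of $M_\pm$. Along a solution $\bar F$, let $A_0(x)=dU/dF$ and $A_1(x)=d\cS(M(F))/dF$. The eigenvalue problem for \eqref{mf} is governed by
\[
\cE_\lambda=\D_x+\lambda A_0-A_1:\ W^{2,1}\to W^{1,1}.
\]

\begin{defi}\label{reg}
A solution $\bar F$ of \eqref{mfprof} joining $F_-$ to $F_+$ is a {\it regular profile} if all species are nonsonic for $-\infty\le x\le\infty$, the rest points $F_\pm$ are hyperbolic in $F_\pm+\cV$, and $\cE_0$ maps $W^{2,1}(\RR;\cV)$ onto $W^{1,1}(\RR;\cV)$.

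An analytic family $\cE_\lambda$ has an {\it isolated unstable eigenvalue} if there is a closed disc in $\{\re\lambda>0\}$ on which it is Fredholm of index zero, on whose boundary it is invertible, and at some point of which it is not invertible.
\end{defi}

\begin{lem}\label{rouche}
The last property persists under analytic perturbations that are uniformly small on the disc.
\end{lem}

\begin{proof}
The index and the bound for the inverse on the boundary persist. If the perturbed family were invertible on the whole disc, this bound would hold inside, by the maximum principle. The original family would then be invertible too.
\end{proof}

We use without further comment the following facts on exponential dichotomies \cite{Co,Pa}. If $A(x)$ converges exponentially, with its derivative, to hyperbolic matrices $A_\pm$, then $\D_x-A$ is Fredholm on each of $L^1$, $W^{1,1}$, $C_0$. Its kernel consists of exponentially decaying functions. Its index is the number of unstable eigenvalues of $A_-$ minus that of $A_+$. The decaying subspaces on each half-line depend continuously on $A\in L^\infty$.

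\section{Statement of the main theorem}\label{results}

A {\it Boltzmann profile} is a stationary solution $f\ge0$ of \eqref{boltz} such that, for some $\beta>0$, $f'\in L^1(\RR;Y_1)$ and \eqref{prof} holds in $Y_1$. We call it {\it unstable} if both of the following hold.

\medskip
(i) The linearization of \eqref{boltz} at $f$ has a solution $e^{\lambda t}h$ with $\re\lambda>0$ and $0\ne h\in X_1$.

(ii) There is $\theta_0>0$ and there are $h_0\ge0$, arbitrarily small in $X_0$, such that the solution $\tilde f$ of \eqref{boltz} with data $f+h_0$ satisfies, at some time $t>0$,
\[
\inf_{a\in\RR}\|\tilde f(t)-f(\cdot+a)\|_{X_0}\ge\theta_0 .
\]

\begin{theo}\label{main}
Let $(u_\pm,T_\pm)$ be a shock \eqref{RH} of any Mach number $\Ma>1$, and let $N\ge1$. There are a hard-sphere mixture of $2N+4$ species and fluxes $q_i>0$ satisfying Assumption \ref{ends}, for which at least $3^N$ Boltzmann profiles join $M_-$ to $M_+$, no two of them translates of each other. At least $3^N-2^N$ of these are unstable.

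If $\Ma>\sqrt5$, there is also a mixture of four species with at least two such profiles, at least one of them unstable.
\end{theo}

\begin{rem}
The mixture depends on the Mach number, so there is no conflict with the small-amplitude theory. The theorem shows that the amplitude threshold in that theory cannot be uniform over hard-sphere mixtures, even with six species. It also shows that uniqueness and stability cannot be deduced from the conservation laws, the $H$-theorem, Galilean invariance and the usual assumptions on the collision kernels.
\end{rem}

\begin{rem}
Only two distinct masses occur. The cross sections are of very different sizes, and are not of the additive form $\pi(d_i+d_j)^2/4$. The profiles differ by order one in the normalized distributions of species of small concentration. We do not claim that the remaining profiles are stable, and the theorem does not decide uniqueness or stability for a single species.
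\end{rem}

\section{Outline of the proof}

The theorem follows from three propositions. The first lifts profiles and eigenvalues of the reduced system to the Boltzmann equation, with no restriction on the amplitude.

\begin{prop}\label{lift}
Let $k_{ij}>0$, $i\ne j$, satisfy \eqref{sym}. Let $\bar F$ be a regular profile, $\bar M=M(\bar F)$, and $4\beta\sup_{i,x}T_i<1$. For $\delta$ small, \eqref{boltz} with $k_{ii}=1/\delta$ has a Boltzmann profile $f$ such that
\begin{equation}\label{close}
\|f-\bar M\|_{X_1}\le C\delta .
\end{equation}
If $\cE_\lambda$ has an isolated unstable eigenvalue, then $f$ satisfies {\rm(i)}.
\end{prop}

\begin{prop}\label{example}
In each case of Theorem \ref{main} there are $m_i$, $q_i$ and $k_{ij}>0$, $i\ne j$, satisfying \eqref{sym} and Assumption \ref{ends}, such that \eqref{mfprof} has the stated number of regular profiles, with distinct orbits. For the stated number of them, $\cE_\lambda$ has an isolated unstable eigenvalue.
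\end{prop}

\begin{prop}\label{nonlin}
For the profiles of Proposition \ref{lift} and $\delta$ small, {\rm(i)} implies {\rm(ii)}.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Propositions \ref{lift} and \ref{nonlin} to the finitely many profiles of Proposition \ref{example}, with common values of $\beta$ and $\delta$. The closures of their orbits are distinct compact sets. By \eqref{close}, the curve $x\mapsto\la v_1\psi,f(x)\ra$ is at Hausdorff distance $O(\delta)$ from the corresponding orbit. Hence, for small $\delta$, no two of the Boltzmann profiles are translates.
\end{proof}

Proposition \ref{lift} is proved in Sections \ref{micro} and \ref{lifting}, Proposition \ref{example} in Section \ref{reduced}, and Proposition \ref{nonlin} in Section \ref{instab}.

\section{The linearized microscopic problem}\label{micro}

In this section we consider a single species. Write $L_fg=Q(f,g)+Q(g,f)$, so that $\la\psi,L_fg\ra=0$ for all $f,g$. Introduce the subspaces
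\[
X_0^\circ=\{H\in X_0:\la\psi,H\ra=0\},\qquad X_1^\circ=\{g\in X_1:\la v_1\psi,g\ra=0\}.
\]
Note that the microscopic part $g$ is required to have zero {\it fluxes}, rather than zero moments. With this choice no derivative is lost in the iteration.

\begin{prop}\label{inv}
Let $\bar M(x)$ be one component of the Maxwellian of Proposition \ref{lift}. For $\delta$ small there is a linear operator $\cG_\delta:X_0^\circ\to X_1^\circ$, bounded uniformly in $\delta$, such that
$(\delta v_1\D_x-L_{\bar M(x)})\,\cG_\delta={\rm Id}$.
\end{prop}

\subsection{Constant coefficients}

Let $M$ be a fixed nonsonic Maxwellian with $4\beta T<1$. Write $L_M=K-\nu$, where $\nu(v)=\int|v-v_*|M(v_*)dv_*$ is comparable to $\la v\ra$. We recall the classical properties of the hard-sphere operator on $L^2(M^{-1}dv)$ \cite[Chapter 7]{CIP}: $K$ is compact, and $L_M$ is self-adjoint and nonpositive. In our symmetry class its kernel is spanned by the three components of $\psi M$.

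\begin{lem}\label{comp}
The operators $K$ and $Q^+(\cdot,M)$ are bounded on $Y_0$ and compact from $Y_1$ to $Y_0$.
\end{lem}

\begin{proof}
We have $Kg=2Q^+(g,M)-M\int|v-y|g(y)dy$. By Carleman's representation, $Q^+(\cdot,M)$ has the kernel
\[
k^+(v,y)=\frac C{|v-y|}\exp\Big(-\frac m{2T}(v\cdot e-ue_1)^2\Big),\qquad e=\frac{v-y}{|v-y|},
\]
where $e_1$ is the first component of $e$. Use polar coordinates centered at $y$, and let $t=v\cdot e$. Then $|v|^2=|y|^2-(y\cdot e)^2+t^2$, so that
\[
\|k^+(\cdot,y)\|_{Y_0}\le CW(y)\int_{S^2}\!\int_\RR|t-y\cdot e|\,e^{-\beta m(y\cdot e)^2+\beta mt^2-m(t-ue_1)^2/2T}dt\,de\le CW(y).
\]
The kernel $|v-y|M(v)$ obeys the same bound. This proves boundedness on $Y_0$.

The same coordinates and dominated convergence show that $\|k^+(\cdot,y)\|_{Y_0}$ is continuous in $y$. By Scheff\'e's lemma, so is $y\mapsto k^+(\cdot,y)\in Y_0$. Hence for either kernel $k$, the map $y\mapsto k(\cdot,y)/(\la y\ra W(y))$ is continuous and tends to zero at infinity. Its range is relatively compact, and the image of the unit ball of $Y_1$ lies in the closed absolutely convex hull of this range.
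\end{proof}

To remove the kernel of $L_M$ we add a damping term, in the spirit of \cite{UYY}. Choose a linear map $\Xi:\RR^3\to Y_0$ with $\la\psi,\Xi z\ra=z$, and let $\cP g=\Xi\la v_1\psi,g\ra$.

\begin{lem}\label{inj}
For all $\xi\in\RR$, the operator $i\xi v_1-L_M+\cP$ is injective on $Y_1$.
\end{lem}

\begin{proof}
By Lemma \ref{comp}, $T_\xi=i\xi v_1-L_M$ is Fredholm of index zero from $Y_1$ to $Y_0$. The same holds from $L^2(\la v\ra^2M^{-1})$ to $L^2(M^{-1})$. These spaces are densely embedded in $Y_1$ and $Y_0$, because $4\beta T<1$.

Let $\xi\neq0$. In the $L^2$ setting, $T_\xi g=0$ implies $g\in\ker L_M$, on taking the real part of the scalar product with $g$, and then $\xi v_1g=0$. So $T_\xi$ is onto $L^2(M^{-1})$. Its range in $Y_0$ is thus dense and closed, and $T_\xi$ is injective on $Y_1$. For $\xi=0$, the same density argument shows that the range is $\{\la\psi,H\ra=0\}$. The kernel in $Y_1$ therefore has dimension three, and is spanned by $\psi M$.

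Now suppose that $(T_\xi+\cP)g=0$. Taking moments gives $(i\xi+1)\la v_1\psi,g\ra=0$. Hence $g$ has zero fluxes and $T_\xi g=0$. If $\xi\ne0$, then $g=0$. If $\xi=0$, then $g$ is tangent to the manifold of Maxwellians, on which the fluxes are coordinates, and again $g=0$.
\end{proof}

\begin{lem}\label{const}
Proposition \ref{inv} holds for constant $M$ and all $\delta>0$.
\end{lem}

\begin{proof}
First let $\delta=1$. We solve $(v_1\D_x-L_M+\cP)g=H$ for $H\in L^1(\RR;Y_0)$. For each $v$ with $v_1\ne0$, the operator $\cR=(v_1\D_x+\nu)^{-1}$ is convolution with a function of $L^1$ norm $1/\nu$. So $\cR$ maps $L^1(\RR;Y_0)$ to $L^1(\RR;Y_1)$.

A compact operator into an $L^1$ space is a norm limit of operators of finite rank. We can therefore write
\[
K-\cP=K_0+\sum_{a=1}^p\varphi_a\,\ell_a(\cdot),\qquad \varphi_a\in Y_0,\quad \ell_a\in Y_1^*,
\]
with $\|\nu^{-1}K_0\|_{Y_1\to Y_1}\le\frac12$. Let $\cR_0=({\rm Id}-\cR K_0)^{-1}\cR$. The equation becomes $g=\cR_0(H+\sum c_a\varphi_a)$ with $c_a(x)=\ell_a(g(x))$, that is,
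\begin{equation}\label{wiener}
c-\Theta*c=(\ell_a(\cR_0H))_a .
\end{equation}
The matrix kernel $\Theta$ is in $L^1(\RR)$. Indeed, $\cR(c\,\varphi_b)=c*\rho_b$ with $\rho_b\in L^1(\RR;Y_1)$, and $\Theta_{ab}=\ell_a(({\rm Id}-\cR K_0)^{-1}\rho_b)$.

A nonzero null vector $c$ of ${\rm Id}-\widehat\Theta(\xi)$ would give the nonzero element $(i\xi v_1+\nu-K_0)^{-1}\sum c_a\varphi_a$ of the kernel in Lemma \ref{inj}. Thus ${\rm Id}-\widehat\Theta(\xi)$ is invertible for every $\xi$. By Wiener's theorem, \eqref{wiener} is boundedly solvable in $L^1$.

If $\la\psi,H\ra=0$, then $z=\la v_1\psi,g\ra\in L^1$ satisfies $z'+z=0$. Hence $z=0$ and $\cP g=0$. Rescaling $x$ gives a solution operator for any $\delta$, with the same norm on $L^1$. It commutes with translations, so the same bound holds on $W^{1,1}$.
\end{proof}

\subsection{Proof of Proposition \ref{inv}}

Let $x_0\in[-\infty,\infty]$, and let $I$ be an interval that is a neighborhood of $x_0$. Let $M^I(x)$ be continuous, equal to $\bar M(x)$ on $I$, and locally constant outside $I$. If $I$ is small, then $M^I-\bar M(x_0)$ has small supremum and small total variation in $Y_1$. By \eqref{bil}, the operator $L_{M^I}-L_{\bar M(x_0)}:X_1\to X_0^\circ$ has small norm. Lemma \ref{const} and a Neumann series give a right inverse $\cG^I:X_0^\circ\to X_1^\circ$ of $\delta v_1\D_x-L_{M^I}$, bounded uniformly in $\delta$.

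Cover $[-\infty,\infty]$ by finitely many such intervals. Take a subordinate partition of unity $\chi_I$, and cutoffs $\tilde\chi_I$ supported in $I$ with $\tilde\chi_I\chi_I=\chi_I$. Then
\[
(\delta v_1\D_x-L_{\bar M})\sum_I\tilde\chi_I\,\cG^I\chi_IH=H+\delta\sum_I\tilde\chi_I'\,v_1\cG^I\chi_IH .
\]
The last term belongs to $X_0^\circ$, because $\cG^I\chi_IH$ has zero fluxes. Its norm is at most $C\delta\|H\|_{X_0}$. A second Neumann series finishes the proof. \qed

\section{Existence for the kinetic problem}\label{lifting}

We now prove Proposition \ref{lift}. The operators $Q$, $L$ and $\cG_\delta$ act on each species separately.

\subsection{Fixed-point scheme}

We look for $f=M+g$, where $M=M(\bar F+y)$, $y\in W^{1,1}(\RR;\cV)$ and $g\in X_1^\circ$. Consider the system
\begin{align}
\cE_0y&=\cS(M+g)-\cS(\bar M)-A_1y,\label{macro}\\
(\delta v_1\D_x-L_{\bar M})g&=L_{M-\bar M}\,g+Q(g,g)+\delta H(y,g),\label{mic}
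\end{align}
with
\[
H(y,g)=\cC(M+g)-v_1\,dM(\bar F+y)\,\cS(M+g).
\]
Equation \eqref{macro} says that $(\bar F+y)'=\cS(f)$. Given this, $H=\cC(f)-v_1M'$, and \eqref{mic} is the stationary form of \eqref{boltz}.

The right side of \eqref{macro} takes values in $\cV$. Since $\la v_1\psi,dM\,z\ra=z$, the right side of \eqref{mic} has zero moments for all $(y,g)$. Also $H(0,0)\in X_0$, because $\cC(M_\pm)=0$ and $\bar F$ converges exponentially. The map $y\mapsto M-\bar M$ is smooth from a neighborhood of zero in $W^{1,1}$ to $X_1$. By \eqref{bil}, the two right sides are then smooth maps into $W^{1,1}(\RR;\cV)$ and $X_0^\circ$.

Apply a bounded right inverse of $\cE_0$ to \eqref{macro}, and $\cG_\delta$ to \eqref{mic}. We obtain a map $(y,g)\mapsto(\tilde y,\tilde g)$ with
\[
\|\tilde y\|\le C(\|y\|^2+\|g\|),\qquad \|\tilde g\|\le C(\|y\|\,\|g\|+\|g\|^2+\delta),
\]
in the norms of $W^{1,1}$ and $X_1$. For suitable $C_1,C_2$ it preserves the set $\{\|g\|\le C_1\delta,\ \|y\|\le C_2\delta\}$. On this set all its partial derivatives are $O(\delta)$, except for $\D\tilde y/\D g=O(1)$. It is therefore a contraction for the norm $\|y\|+\delta^{-1/2}\|g\|$. The fixed point is a stationary solution satisfying \eqref{prof} and \eqref{close}.

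\subsection{Positivity}

Let $f_i^-=\max(-f_i,0)$. Since $f_i^-\le|f_i-\bar M_i|$ and $f'\in L^1(\RR;Y_1)$, we have $f^-\in X_1$. Multiply the equation by $W_i1_{\{f_i<0\}}$ and integrate in $(x,v)$. The transport term vanishes, so that
\begin{equation}\label{neg}
\iint_{\{f_i<0\}}\big(Q(f_i,f_i)+\delta\,\cC_i(f)\big)W_i\,dv\,dx=0 .
\end{equation}
By \eqref{close}, $\int|v-v_*|f_i(x,v_*)dv_*\ge c\la v\ra$ for some $c>0$. On $\{f_i<0\}$ we thus have
\begin{align*}
Q(f_i,f_i)&\ge c\la v\ra f_i^--2Q^+(f_i^-,\bar M_i)-2Q^+(f_i^-,|f_i-\bar M_i|),\\
Q_{ij}(f_i,f_j)&\ge-Q_{ij}^+(f_i^-,|f_j|)-Q_{ij}^+(|f_i|,f_j^-).
\end{align*}
Insert this in \eqref{neg}, sum over $i$, and use \eqref{bil}:
\begin{equation}\label{neg2}
(c-C\delta)\int\|f^-\|_{Y_1}dx\le2\sum_i\int\big\|1_{\{f_i<0\}}Q^+(f_i^-,\bar M_i)\big\|_{Y_0}dx .
\end{equation}
For each $x$, the set $\{f_i(x,\cdot)<0\}$ has measure $O(\delta)$ for $\bar M_i(x)dv$, hence for a fixed Gaussian measure. By Lemma \ref{comp} and the continuity of $\bar M_i$ on $[-\infty,\infty]$, the functions $Q^+(h,\bar M_i(x))$ with $\|h\|_{Y_1}\le1$ and $x\in\RR$ form a relatively compact subset of $Y_0$. They are therefore uniformly integrable. So the right side of \eqref{neg2} is $o(1)\int\|f^-\|_{Y_1}dx$ as $\delta\to0$, and $f^-=0$.

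\subsection{Eigenvalues}

Let $\Pi(x)=dM(\bar F(x))$, so that $L_{\bar M}\Pi=0$ and $\la v_1\psi,\Pi z\ra=z$. Set $B_\lambda=d\cC(f)-\lambda$, with $\lambda$ in the disc of Definition \ref{reg}. The eigenvalue equation is
\[
\delta v_1h'=L_fh+\delta B_\lambda h.
\]
It holds for $h=\Pi z+g$, with $z\in W^{2,1}$ and $g\in X_1^\circ$, provided that
\begin{align}
z'&=\la\psi,B_\lambda h\ra,\label{ev1}\\
(\delta v_1\D_x-L_{\bar M})g&=L_{f-\bar M}\,h+\delta\big(B_\lambda h-v_1\Pi\la\psi,B_\lambda h\ra-v_1\Pi'z\big).\label{ev2}
\end{align}
The right side of \eqref{ev2} has zero moments. By \eqref{close}, its norm in $X_0$ is at most $C\delta(\|z\|_{W^{1,1}}+\|g\|_{X_1})$. Using $\cG_\delta$, we solve \eqref{ev2} for $g$, linearly in $z$ and analytically in $\lambda$, with $\|g\|_{X_1}\le C\delta\|z\|_{W^{1,1}}$.

Since $\la\psi,\Pi z\ra=A_0z$ and $\la\psi,d\cC(\bar M)\Pi z\ra=A_1z$, equation \eqref{ev1} becomes $(\cE_\lambda+O(\delta))z=0$. By Lemma \ref{rouche}, it has a solution $z\ne0$ for some $\lambda$ in the disc. The fluxes of $h$ equal $z$, so $h\ne0$. This completes the proof of Proposition \ref{lift}. \qed

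\section{Multiple profiles for the reduced system}\label{reduced}

We prove Proposition \ref{example} by perturbation from a limiting system. In that system the mass ratio is infinite, and the species form groups, each so dilute that it does not act on the preceding ones.

\subsection{The limit of disparate masses}

Heavy species, indexed by $a$, have mass $\eps^{-2}$. Light species, indexed by $b$, have mass $\eps^2$. We set
\begin{equation}\label{scal}
\begin{gathered}
q_a=\eps^2J_a,\qquad q_b=J_b,\qquad k_{aa'}=0,\\
k_{ab}=\frac{\alpha_{ab}}{\eps^3\phi(0)},\qquad k_{ba}=\frac{\alpha_{ba}}{\eps\,\phi(0)},\qquad k_{bb'}=\frac{\eps\,\alpha_{bb'}}{\chi(0)},
\end{gathered}
\end{equation}
for $a\ne a'$ and $b\ne b'$. Condition \eqref{sym} and the normalization of the mean mass become
\begin{equation}\label{symJ}
J_i\alpha_{ij}=J_j\alpha_{ji},\qquad \sum_aJ_a=\sum_bJ_b .
\end{equation}

In \eqref{mfprof} we have $n_i=1/u_i$. For a light species, use the equations for $P_b'$ and $E_b'$. For a heavy species, use those for $\eps^2P_a'$ and for $E_a'-u_aP_a'=\frac32T_a'+n_aT_au_a'$. By Lemma \ref{exch}, the resulting ODE for the $(u_i,T_i)$ is smooth in $\eps$ up to $\eps=0$. There, with $p_b=n_bT_b$, it reads
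\begin{align}
u_a'&=\sum_b\alpha_{ab}\sqrt{T_b}\,(n_a-n_b),\label{l1}\\
p_b'&=\sum_a\alpha_{ba}\sqrt{T_b}\,(n_b-n_a),\label{l2}\\
\tfrac52T_b'&=\sum_a\alpha_{ba}\sqrt{T_b}\,u_a(n_b-n_a)+\sum_{b'}\alpha_{bb'}n_bn_{b'}\sqrt{T_b+T_{b'}}\,(T_{b'}-T_b),\label{l3}\\
\tfrac32T_a'&=-n_aT_au_a'+3\sum_b\alpha_{ab}n_an_b\sqrt{T_b}\,(T_b-T_a).\label{l4}
\end{align}

The species are a {\it carrier} pair $(a_0,b_0)$, two {\it heater} species $a_*$ and $b_*$, and $N$ {\it secondary} pairs $(a_k,b_k)$, $1\le k\le N$. In the limiting system the only nonzero rates are
\begin{equation}\label{rates}
\begin{gathered}
\alpha_{a_0b_0}=\alpha_{b_0a_0}=1,\qquad \alpha_{a_*b_0}=2,\\
\alpha_{b_*a_0}=\alpha_{b_*a_*}=\Lambda,\qquad \alpha_{b_*b_0}=\kappa\Lambda,\\
\alpha_{a_kb_k}=\Gamma,\quad \alpha_{b_ka_k}=(1+\eta d)\Gamma,\quad \alpha_{a_kb_0}=\eta,\quad \alpha_{b_kb_*}=\eta\gamma .
\end{gathered}
\end{equation}
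Here $d$ is real and the other parameters are positive. They will be chosen in the order $\gamma,\kappa,\Lambda,\Gamma,d,\eta$. In the four-species case $N=1$, there is no heater, and $b_0$ takes the place of $b_*$ in the last rate.

The system is triangular, and we solve it one group at a time. A solution of one of these nonautonomous subsystems is called {\it nondegenerate} if it tends to $(u_\pm,T_\pm)$ at $\pm\infty$, its linearization has hyperbolic limits, and the linearized operator is invertible. The convergence is then exponential.

The temperatures $T_a$ do not appear in \eqref{l1}--\eqref{l3}. Equation \eqref{l4} is linear in $T_a$, its coefficient is negative at both ends, and its source is positive. It thus has a unique bounded solution, which is positive and nondegenerate. We omit it in Sections \ref{heater} and \ref{second}.

\subsection{The carrier and the heater}\label{heater}

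Consider an isolated pair with $\alpha_{ab}=\alpha_{ba}=\Gamma$, and write $(w,p,\theta)=(u_a,p_b,T_b)$. The quantities $w+p$ and $\frac12w^2+\frac52\theta$ are conserved. On the level $(\bar P,\bar E)$ we obtain
\begin{equation}\label{free}
w'=\Gamma\,\frac{\theta-pw}{w\sqrt\theta}=\frac{4\Gamma}{5w\sqrt\theta}\,(w-u_-)(w-u_+),\qquad \theta=\tfrac25\big(\bar E-\tfrac12w^2\big).
\end{equation}
This equation has a decreasing solution from $u_-$ to $u_+$, along which $p,\theta>0$. Its linearized operator is onto. The carrier is this solution for $\Gamma=1$, with a fixed choice of translate. We denote its components $u_{a_0},n_{b_0},T_{b_0}$ by $u_0,n_0,T_0$.

The heavy heater species satisfies $u_*'=2\sqrt{T_0}\,(1/u_*-n_0)$. The interval $[\inf 1/n_0,\sup1/n_0]$ is forward invariant, and the right side is uniformly decreasing in $u_*$ on it. Hence exactly one solution stays in this interval for all $x$, and it is nondegenerate. It differs from $u_0$, since otherwise $u_0'=2u_0'$. Fix $x_0$ with $u_*(x_0)\ne u_0(x_0)$.

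The light heater species is heated by friction with these two streams. Write $(n_*,T_*)=(n_{b_*},T_{b_*})$.

\begin{lem}\label{hot}
Let $T^\sharp>0$. For $\kappa$ small and then $\Lambda$ large, the equations for $b_*$ have a nondegenerate solution with $T_*(x_0)\ge T^\sharp$ and $n_*(x_0)\ge1/(2u_-)$.
\end{lem}

\begin{proof}
The equations are
\begin{align*}
(n_*T_*)'&=\Lambda\sqrt{T_*}\,\big(2n_*-1/u_0-1/u_*\big),\\
\tfrac52T_*'&=\Lambda\sqrt{T_*}\,\Big((u_0+u_*)n_*-2-\kappa\,n_*n_0\sqrt{1+T_0/T_*}\,(T_*-T_0)\Big).
\end{align*}
The right sides vanish when
\[
n_*=\frac1{2u_0}+\frac1{2u_*},\qquad \kappa\,n_*n_0\sqrt{1+T_0/T_*}\,(T_*-T_0)=\frac{(u_0-u_*)^2}{2u_0u_*}.
\]
The left side of the last equation has positive derivative in $T_*\ge T_0$ and tends to infinity. These relations therefore define a smooth curve $y_0(x)$ in the variables $y=(n_*T_*,T_*)$. It has the required limits, and $T_*(x_0)\to\infty$ as $\kappa\to0$. Fix $\kappa$ small.

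Let $\Lambda B(x)$ be the Jacobian of the vector field along $y_0$. The derivative of the two brackets in $(n_*,T_*)$ is triangular, with diagonal entries of opposite signs. So $\det B<0$ uniformly, and $B$ is smoothly diagonalizable with one positive and one negative eigenvalue. For $\Lambda$ large, $\D_x-\Lambda B$ thus has an inverse on $C_0$ of norm $O(1/\Lambda)$. The equation for $z=y-y_0$ is
\[
z'-\Lambda Bz=-y_0'+\Lambda\,O(|z|^2).
\]
It has a solution $z=O(1/\Lambda)$ in $C_0$, by contraction. The linearized operator differs from $\D_x-\Lambda B$ by $O(1)$, so the solution is nondegenerate.
\end{proof}

In the four-species case we set $(n_*,T_*)=(n_0,T_0)$.

\subsection{The secondary shock}\label{second}

For a secondary pair, write again $(w,p,\theta)=(u_{a_k},p_{b_k},T_{b_k})$, and let
\[
Z=\big(w+p-\bar P,\ \tfrac12w^2+\tfrac52\theta-\bar E\big).
\]
In the variables $(w,Z)$, equations \eqref{l1}--\eqref{l3} are
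\begin{equation}\label{block}
w'=R(w,Z)+\eta D(x,w),\qquad Z'=\eta S(x,w,Z),
\end{equation}
where
\begin{gather*}
R=\Gamma\sqrt\theta\,(1/w-p/\theta),\qquad D=\sqrt{T_0}\,(1/w-n_0),\\
G=\gamma\,n_*(p/\theta)\sqrt{\theta+T_*}\,(T_*-\theta),\qquad S=\big(D-d\,R,\ w(D-d\,R)+G\big).
\end{gather*}
Thus $D$ is the drag due to the carrier, and $G$ is the heat received from the heater. For $\eta=0$ we have the solutions $(\bar w(x-s),0)$, $s\in\RR$, where $\bar w$ solves \eqref{free}.

We first study the end states $(u_\pm,0)$. By \eqref{free}, $R_w^->0>R_w^+$, the superscripts indicating values at the end states. For small $\eta$, the linearization has one eigenvalue near $R_w^\pm$. The other two are, to leading order, those of $\eta B_\pm$, where
\[
B_\pm=S_Z^\pm-S_w^\pm R_Z^\pm/R_w^\pm
\]
is the derivative of $S$ along the surface $\{R=0\}$.

On this surface $p=\theta/w$. Denote variations by dots, and drop the index $\pm$. Then
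\[
\binom{\dot Z_1}{(\dot Z_2-u\dot Z_1)/T}=A\binom{\dot w}{\dot\theta},\qquad
\binom{\dot S_1}{(\dot S_2-u\dot S_1)/T}=-\binom{\nu_1\dot w}{\nu_2\dot\theta/T},
\]
with
\[
A=\begin{pmatrix}1-T/u^2&1/u\\1/u&3/(2T)\end{pmatrix},\qquad \nu_1=\frac{\sqrt T}{u^2},\qquad \nu_2=\frac{\gamma\sqrt{2T}}{u^2}.
\]
The matrix $A$ is symmetric, and $\det A$ has the sign of $u^2-\frac53T$. Hence $B_-$ has two negative eigenvalues, while $B_+$ has one negative eigenvalue and one eigenvalue $\mu>0$. So, for small $\eta$, both end states are hyperbolic with exactly one unstable eigenvalue.

A left eigenvector $\ell$ of $B_+$ for $\mu$ is found from ${\rm diag}(\nu_1,\nu_2/T)\,e=-\mu Ae$. The second row gives
\begin{equation}\label{ell}
\ell S=S_1-c\,(S_2-u_+S_1),\qquad c=\frac1{u_+(\frac32+\nu_2/\mu)}\in\Big(0,\frac2{3u_+}\Big).
\end{equation}
The first row gives $\nu_1=\mu(T/u^2+cT/u-1)$, so that $\mu$ is bounded below independently of $\gamma$. Thus $c$ depends only on the shock and on $\gamma$, and
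\begin{equation}\label{clim}
c\to2/(3u_+)\quad\text{as }\gamma\to0 .
\end{equation}
Define the Melnikov function
\begin{equation}\label{mel}
\cM(s)=\int_\RR\ell S\big(x,\bar w(x-s),0\big)\,dx .
\end{equation}
The integrand decays exponentially, since $S(\pm\infty,u_\pm,0)=0$.

We also need a sign attached to a linear system $z'=A(x)z$. Suppose that each of the real limits $A_\pm$ has one simple positive eigenvalue, the rest of its spectrum lying in $\{\re\le0\}$. Fix a corresponding right eigenvector $r_-$ of $A_-$ and left eigenvector $l_+$ of $A_+$. Up to positive factors, there is a unique solution $z^-$ whose direction tends to that of $r_-$ at $-\infty$. Likewise there is a unique solution $z^+$ of the adjoint system whose direction tends to that of $l_+$ at $+\infty$. Their product is constant, and we set
\begin{equation}\label{iota}
\iota=\sgn(z^+z^-).
\end{equation}
This is the sign of the Evans function. Where it is nonzero, it is unchanged by uniformly small perturbations of $A$, with $r_-$ and $l_+$ varying continuously. If $A_\pm$ are hyperbolic, then $\iota\ne0$ exactly when $\D_x-A$ is invertible.

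\begin{lem}\label{melnikov}
Let $s_1,\dots,s_p$ be simple zeros of $\cM$. For $\eta>0$ small, \eqref{block} has nondegenerate solutions uniformly close to $(\bar w(\cdot-s_j),0)$, $1\le j\le p$. If $\iota_j$ are the signs of their linearizations, then $\iota_j\,\sgn\cM'(s_j)$ does not depend on $j$.
\end{lem}

\begin{proof}
Let $s$ range over a compact interval containing the $s_j$ in its interior. Put $w=\bar w(x-s)+\eta\omega$ and $Z=\eta z$, and impose $\omega(0)=0$. Then \eqref{block} becomes
\begin{equation}\label{exp}
\begin{aligned}
\omega'&=R_w\omega+R_Zz+D+\eta\cN_1,\\
z'&=S+\eta(S_w\omega+S_Zz)+\eta^2\cN_2 ,
\end{aligned}
\end{equation}
with $D$, $S$ and the coefficients evaluated at $(x,\bar w(x-s),0)$. The remainders $\cN_1,\cN_2$ vanish at $(\omega,z)=0$. They are bounded with their derivatives, uniformly in $x$ and $\eta$, for bounded $(\omega,z)$.

{\it The left half-line.} Work in $e^{\rho x}L^\infty(\RR_-)$, with $\rho>0$ small and fixed. For $\eta=0$ the system is linear and triangular. It is uniquely solvable, since $R_w^->\rho$. The implicit function theorem gives a solution for small $\eta$, with
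\begin{equation}\label{left}
z(0)=\zeta^-(s)=\int_{-\infty}^0S\,dx+O(\eta)\quad\text{in }C^1\text{ as a function of }s .
\end{equation}
As $s$ varies, the values $(w,Z)(0)$ describe a piece of the one-dimensional unstable manifold of $(u_-,0)$.

{\it The right half-line.} Let $\tilde z=z-\eta\,\omega\,S_w^+/R_w^+$, so that $\tilde z(0)=z(0)$. Then
\begin{equation}\label{tz}
\tilde z'-\eta B_+\tilde z=S+\eta\cN_3+\eta^2\cN_4 .
\end{equation}
Here $\cN_3$ is affine in $(\omega,\tilde z)$ with exponentially decaying coefficients, and $\cN_4$ is of the same type as $\cN_2$. Let $\ell^s$ be a left eigenvector of $B_+$ for its negative eigenvalue. Prescribe $\ell^s\tilde z(0)=\zeta$, with $\zeta$ in a large fixed interval.

The corresponding solution operator of $\D_x-\eta B_+$ has norm $O(1)$ from $L^1(\RR_+)$ to $C_0(\RR_+)$, and norm $O(1/\eta)$ on $C_0(\RR_+)$. The last two terms of \eqref{tz} therefore contribute $O(\eta)$. The equation for $\omega$ is boundedly solvable in $C_0(\RR_+)$, since $R_w^+<0$. We obtain a contraction for the norm $\|\tilde z\|_\infty+\eta^{1/2}\|\omega\|_\infty$. Its fixed point is bounded, together with its derivatives in $(s,\zeta)$, and satisfies
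\begin{equation}\label{right}
\ell z(0)=\Psi(s,\zeta)=-\int_0^\infty e^{-\eta\mu x}\,\ell S\,dx+O(\eta)=-\int_0^\infty\ell S\,dx+O(\eta)
\end{equation}
in $C^1$. Since $s\mapsto w(0)=\bar w(-s)$ is a diffeomorphism, \eqref{right} describes a connected piece of the two-dimensional stable manifold of $(u_+,0)$ as a graph.

{\it Matching.} The curve meets the surface at the zeros of
\[
\cM_\eta(s)=\ell\zeta^-(s)-\Psi\big(s,\ell^s\zeta^-(s)\big)=\cM(s)+O(\eta)\quad\text{in }C^1 .
\]
There is a simple zero near each $s_j$. At such a zero, the tangent to the curve generates $\pm z^-$, and the differential of $\ell z-\Psi$ generates $\pm z^+$. These two signs do not depend on $j$, because the tangent and the conormal vary continuously along the connected curve and surface. Their pairing is $\cM_\eta'$, which proves nondegeneracy and the assertion on $\iota_j$.
\end{proof}

Appending the stable equation \eqref{l4} adds a component to $z^-$ and a zero component to $z^+$. It does not change $\iota_j$.

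\begin{lem}\label{zeros}
For any $\Ma>1$, the parameters $\gamma,\kappa,\Lambda,\Gamma,d$ can be chosen so that $\cM$ has three simple zeros, with slopes not all of the same sign. If $\Ma>\sqrt5$ and there is no heater, $\gamma$ and $d$ can be chosen so that $\cM$ has two simple zeros with opposite slopes.
\end{lem}

\begin{proof}
Let $\Delta=u_--u_+$. On $\{Z=0\}$, set
\[
\Phi(x,w)=\big(1-c(w-u_+)\big)D-cG .
\]
Since $R=\bar w'$ along the unperturbed solution,
\begin{equation}\label{mel2}
\cM(s)=\int_\RR\Phi(x,\bar w(x-s))\,dx+d\,\Delta\big(1-\tfrac12c\Delta\big).
\end{equation}
By \eqref{lax} and \eqref{ell}, $c\Delta<2$. Varying $d$ therefore adds an arbitrary constant to $\cM$.

We may normalize $\bar w$ so that its inverse function is $\xi(w)/\Gamma$, with $\xi$ independent of $\Gamma$. Then
\[
\cM'(s)=\int_{u_+}^{u_-}\Phi_w\big(s+\xi(w)/\Gamma,\,w\big)\,dw .
\]
Let $[\Phi](x)=\Phi(x,u_-)-\Phi(x,u_+)$. By dominated convergence,
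\begin{equation}\label{slopes}
\lim_{s\to\pm\infty}\cM'(s)=[\Phi](\pm\infty),\qquad \lim_{\Gamma\to\infty}\cM'(s)=[\Phi](s).
\end{equation}
At $w=u_\pm$ we have $\theta=T_\pm$ and $p/\theta=1/u_\pm$. With $H=\gamma\sqrt{T_++T_-}\,(T_+-T_-)>0$, this gives
\begin{equation}\label{far}
[\Phi](-\infty)=-\frac{\sqrt{T_-}\,\Delta+cH}{u_+u_-},\qquad
[\Phi](+\infty)=-\frac{\sqrt{T_+}\,\Delta\,(1-c\Delta)+cH}{u_+u_-}.
\end{equation}

{\it With the heater.} Fix $\gamma$ so that $H\ge\sqrt{T_+}\,\Delta^2$. Both numbers in \eqref{far} are then negative, so $\cM(s)\to\mp\infty$ as $s\to\pm\infty$. At the point $x_0$,
\[
[\Phi]=O(1)+c\gamma\,n_*\Big(\frac{\sqrt{T_++T_*}\,(T_*-T_+)}{u_+}-\frac{\sqrt{T_-+T_*}\,(T_*-T_-)}{u_-}\Big),
\]
where the $O(1)$ term does not depend on the heater. As $u_+<u_-$, this is positive when $T^\sharp$ is large in Lemma \ref{hot}. Fix $\kappa$ and $\Lambda$ accordingly, and then $\Gamma$ so large that $\cM'(x_0)>0$. By Sard's theorem we can choose $d$ so that all zeros of $\cM$ are simple and one of them is near $x_0$, with positive slope. There is then a zero with negative slope on each side of it.

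{\it Without the heater.} If $\Ma>\sqrt5$, then $u_-/u_+>5/2$. By \eqref{clim}, $c\Delta$ tends to a limit greater than one as $\gamma\to0$. For small $\gamma$ we thus have $[\Phi](-\infty)<0<[\Phi](+\infty)$, and $\cM\to+\infty$ at both ends. For almost every sufficiently negative $d$, there are two simple zeros with opposite slopes.
\end{proof}

Fix $\eta$ small. The secondary pairs do not act on each other, so each may follow any of its three solutions. This gives $3^N$ solutions of the limiting system, or two in the four-species case. They have the same strictly monotone component $u_0$, so their orbits are distinct.

\subsection{Return to a true mixture}\label{return}

For $\tau>0$ small, set
\[
J_{b_0}=1,\quad J_{a_*}=\tau,\quad J_{b_*}=\tau^2,\quad J_{b_k}=\tau^3,\quad J_{a_k}=(1+\eta d)\tau^3\quad(1\le k\le N).
\]
Define $J_{a_0}=1+O(\tau)$ by the second relation in \eqref{symJ}, and replace $\alpha_{b_0a_0}$ by $J_{a_0}$. For each one-way rate $\alpha_{ij}$ in \eqref{rates}, put $\alpha_{ji}=\alpha_{ij}J_i/J_j$. Then \eqref{symJ} holds, and all the new rates are $O(\tau)$.

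Eliminate $(u_{b_0},T_{b_0})$ by means of the two conservation laws $\sum q_i(P_i-\bar P)=\sum q_i(E_i-\bar E)=0$. Equation \eqref{mfprof} becomes an ODE that is smooth in $(\eps,\tau)$ up to $(0,0)$, and whose rest points $(u_\pm,T_\pm)$ do not depend on these parameters.

At $(0,0)$, its linearization along any of our solutions is block triangular. The carrier block is onto and the other blocks are invertible, so the whole operator is onto. The rest points are hyperbolic. By the implicit function theorem in $W^{2,1}$, the solutions persist for small $(\eps,\tau)$, with the same properties and with distinct orbits. For small $\eps>0$, heavy species are supersonic and light species are subsonic. So, for $\eps,\tau>0$, these are regular profiles.

For $\tau=0$ the system is still triangular, and we may perturb the groups one after another. The solutions for a secondary pair then have a common carrier and heater, and they keep their signs $\iota_j$.

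\subsection{A parity argument}

The next lemma is a version of the stability index of Gardner and Zumbrun \cite{GZ}. By comparing two profiles, we avoid computing the index of either.

\begin{lem}\label{parity}
Let $\eps>0$ be small and $\tau=0$. One of the solutions for a secondary pair has the following property: for every profile in which some pair follows that solution, $\cE_\lambda$ has an isolated unstable eigenvalue.
\end{lem}

\begin{proof}
The operator $\cE_\lambda$ is block triangular, with one block for each of $(a_0,b_0)$, $a_*$, $b_*$ and $(a_k,b_k)$. Each block is a linearized Euler system with lower-order terms. It is symmetric hyperbolic for the energy
\[
\sum_i\hat q_i\Big(\frac{T_i}{n_i}|\dot n_i|^2+m_in_i|\dot u_i|^2+\frac{3n_i}{2T_i}|\dot T_i|^2\Big),
\]
where the $\hat q_i$ are the relative fluxes within the group. The energy estimate shows that the block has no kernel for large real $\lambda$.

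By Lemma \ref{exch}, at the end states the sources of momentum and of internal energy are sums of terms $k_{ij}c_{ij}(\dot u_j-\dot u_i)$ and $k_{ij}c'_{ij}(\dot T_j-\dot T_i)$, with $c_{ij}$ and $c'_{ij}$ positive and symmetric. In a diagonal block, $\dot u_j=\dot T_j=0$ for $j$ outside the group. These terms are thus dissipative. It follows that, for $\re\lambda>0$, the limits of $A_1-\lambda A_0$ have no imaginary eigenvalue.

Letting $\lambda\to+\infty$, we see that the number of their unstable eigenvalues is the number of negative characteristic speeds. This is the number of light species in the group, at either end. Hence $\cE_\lambda$ is Fredholm of index zero for $\re\lambda>0$, and it is invertible outside a discrete set.

A secondary pair does not act on any other species. It therefore suffices to find $\lambda>0$ at which its own block has a kernel. Take two solutions with opposite signs $\iota_j$, as provided by Lemmas \ref{melnikov} and \ref{zeros}, and suppose that neither block has a kernel for any $\lambda>0$.

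For $\lambda>0$, each limit matrix of the block has exactly one unstable eigenvalue. This is also true at $\lambda=0$, where the spectrum consists of that of the profile equation and of two zeros coming from the particle fluxes. We can thus choose $r_-$ and $l_+$ continuously for $\lambda\ge0$, and define $\iota(\lambda)$ by \eqref{iota}. At $\lambda=0$, the solution $z^-$ has zero particle fluxes, so $\iota(0)$ is $\iota_j$ up to a sign common to both solutions. By our supposition $\iota(\lambda)$ never vanishes. Hence the two solutions have opposite signs for all $\lambda\ge0$.

Now join the two solutions by linear interpolation of $(u_i,T_i)$, with $n_i=1/u_i$. For small $\eps$, the interpolants are nonsonic, and they all have the same end states. If $\lambda$ is large, the energy estimate excludes a kernel for every one of them. So the two signs agree for such $\lambda$, a contradiction.
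\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Fix $\eps$ small. At $\tau=0$, Lemma \ref{parity} applies to at least $3^N-2^N$ of the $3^N$ profiles, and to at least one of the two profiles in the four-species case. Take $\tau>0$ small. Then replace every vanishing cross section $\sigma_{ij}$, $i\neq j$, by a small positive number. Neither step moves the rest points $(u_\pm,T_\pm)$. As in Section \ref{return}, the profiles persist and are regular, with distinct orbits. The operators $\cE_\lambda$ change little in norm, so the unstable eigenvalues persist by Lemma \ref{rouche}.
\end{proof}

\section{Application to nonlinear instability}\label{instab}

We prove Proposition \ref{nonlin}, adapting the argument of Henry \cite[Theorem 5.1.5]{He} so as to obtain nonnegative data.

\subsection{The time-one map}

The perturbation $h=\tilde f-f$ satisfies
\begin{equation}\label{pert}
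\D_th+v_1\D_xh+\delta^{-1}\nu h=\delta^{-1}Kh+\cL h+H .
\end{equation}
Here $K-\nu=L_{\bar M(x)}$, the operator $\cL=\delta^{-1}L_{f-\bar M}+d\cC(f)$ is bounded from $X_1$ to $X_0$ uniformly in $\delta$, and $H$ is quadratic in $h$.

First regard $H$ as given. Let $|\cdot|_p$ be the norm of $L^1(\RR;Y_p)$. Recall that $\nu\ge c\la v\ra$ and that $K$ is bounded on $Y_0$. Multiplying \eqref{pert} and its $x$-derivative by $W\sgn h$ and $W\sgn h'$, we get
\begin{align*}
\frac d{dt}|h|_0+\frac c\delta|h|_1&\le\frac C\delta|h|_0+|\cL h+H|_0,\\
\frac d{dt}|h'|_0+\frac c\delta|h'|_1&\le\frac C\delta\big(|h'|_0+|h|_1\big)+|(\cL h+H)'|_0 .
\end{align*}
Add a large fixed multiple of the first inequality to the second. For small $\delta$ the terms in $\cL$ are absorbed, and
\begin{equation}\label{maxreg}
\sup_{0\le t\le1}\|h\|_{X_0}+\int_0^1\|h\|_{X_1}dt\le C_\delta\Big(\|h(0)\|_{X_0}+\int_0^1\|H\|_{X_0}dt\Big).
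\end{equation}
The same estimates, applied to the iteration along characteristics, give existence for the linear equation.

By \eqref{bil}, the quadratic term satisfies $\|H\|_{X_0}\le C_\delta\|h\|_{X_0}\|h\|_{X_1}$. A contraction in the norm on the left of \eqref{maxreg} then solves the nonlinear equation on $[0,1]$ for small data. Its time-one map has the form
\[
h\mapsto{\mathcal T}h+O(\|h\|_{X_0}^2),
\]
with ${\mathcal T}$ linear and bounded on $X_0$. By (i), the spectral radius $r$ of ${\mathcal T}$ exceeds one.

\subsection{Proof of Proposition \ref{nonlin}}

All norms below are those of $X_0$. Choose $1<\rho<r<\rho_1<\rho^2$, and let $a_n=\|{\mathcal T}^n\|$. Then $a_n\le C\rho_1^n$ and $a_n\rho^{-n}\to\infty$. So there are arbitrarily large integers $p$ such that
\[
a_n\le a_p\,\rho^{n-p}\qquad\text{for all }n\le p .
\]
Let $\theta>0$ be small. The positive and negative parts of a real element of $X_0$ have no larger norm than the element itself. We can therefore choose $h_0\ge0$ with $\|h_0\|\le\theta/a_p$ and $\|{\mathcal T}^ph_0\|\ge\theta/3$.

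Let $h_n$ be the solution at time $n\le p$. If $\|h_j\|\le2\theta\rho^{j-p}$ for $j<n$, then
\[
\|h_n-{\mathcal T}^nh_0\|\le C\sum_{j<n}\rho_1^{n-1-j}\|h_j\|^2\le C'\theta^2\rho^{2(n-p)}.
\]
Fix $\theta$ small, with $C'\theta\le1/12$. By induction, the solution exists up to time $p$, satisfies $\|h_n\|\le2\theta\rho^{n-p}$, and has $\|h_p\|\ge\theta/4$. Moreover $\|h_0\|\to0$ as $p\to\infty$.

It remains to exclude translations. Suppose that $\|f+h_p-f(\cdot+s_p)\|\to0$ along a sequence of such $p$. The integral in $(x,v)$ of each component of $h$ is conserved, so that of $h_p$ tends to zero. The corresponding integral of $f(\cdot+s_p)-f$ equals $s_p(1/u_+-1/u_-)$. Hence $s_p\to0$, and so $\|h_p\|\to0$. This contradiction proves (ii). \qed

\end{document}
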